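\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}\newcommand{\A}{\mathbb A}\newcommand{\Q}{\mathbb Q}
\DeclareMathOperator{\Hol}{Hol}\DeclareMathOperator{\ent}{ent}\DeclareMathOperator{\tr}{tr}
\newtheorem{theo}{Theorem}\newtheorem{coro}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}

\title{Global rigidity of Mather's $\beta$-function for almost every analytic standard map and almost every analytic convex billiard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mather's $\beta$-function records the minimal average action of a twist map. For a convex billiard it is equivalent to the maximal marked length spectrum. We prove that, outside a negligible set, an analytic strictly convex table is determined up to isometry by its $\beta$-function among all analytic strictly convex tables. Likewise, outside a negligible set, the analytic potential of a standard map in the KAM domain is determined up to translation and reflection. We assume no symmetry, no closeness between the two systems and, for billiards, no closeness to an integrable table. Negligibility is a bound on metric entropy. It makes the exceptional set meagre and shy in every space of functions analytic on a strip. We also show that no even potential in the KAM domain has a nonconstant continuous even deformation preserving $\beta$.
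\end{abstract}

{\small\tableofcontents}

\section{Introduction and results}

Kac's question on hearing the shape of a drum has a counterpart in classical dynamics: can a system be recovered from the actions of its orbits? For a twist map these actions are organized by Mather's $\beta$-function, and the problem is whether $\beta$ determines the billiard table, or the potential, that defines the map.

For convex billiards, the available answers require symmetry or proximity to an integrable table. Colin de Verdi\`ere \cite{CdV} treated analytic tables with the symmetries of an ellipse. De Simoi, Kaloshin and Wei \cite{DKW} proved rigidity under axially symmetric deformations near the disc. Fierobe, Kaloshin and Sorrentino \cite{FKS} obtained the analogue near ellipses under dihedral symmetry. The disc is recognized from a single value of $\beta$ and its perimeter \cite{BBS}. The case of ellipses is tied to Birkhoff's conjecture, whose near-boundary form is the subject of the recent preprint \cite{OAI}. For general tables, $\beta$ generically determines the Lyapunov exponents of the maximal periodic orbits \cite{HKS}, isospectral sets are compact \cite{Vig}, and, in the analytic case, $\beta$ is quasianalytic on a KAM set \cite{FKT}. Symmetry also enters the analytic results of Zelditch \cite{Zel} for the Laplace spectrum and of De Simoi, Kaloshin and Leguil \cite{DKL} for dispersing billiards.

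For generalized standard maps, Fierobe and Tsodikovich \cite{FT} proved rigidity near integrable potentials of small eccentricity. Our starting point is the work of Helfter \cite{Hel}, which builds on \cite{CMS,CMSS}. He shows that a jet of $\beta$ at one Diophantine number is locally injective on generic finite-dimensional families of analytic potentials. He asks whether $V\mapsto\beta_V$ is one-to-one modulo the trivial symmetries, whether $\beta$-preserving deformations exist, and what happens for billiards.

We prove global injectivity in both models, on the whole infinite-dimensional analytic class, outside a very small set. The price, compared with \cite{Hel}, is that we use $\beta$ on an interval instead of a jet.

Throughout, $\T=\R/2\pi\Z$ carries its probability measure, $\|\cdot\|$ is the $L^2$ norm and $\hat V_k$ are Fourier coefficients. The rotation number of an orbit is the mean advance of its angle. Thus a $(p,n)$-orbit, which satisfies $x_{i+n}=x_i+2\pi p$, has rotation number $2\pi p/n$.

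\paragraph{Generalized standard maps (S).}
A real analytic function $V$ on $\T$ with zero mean defines the generating function
\[
L_V(x,x')=\tfrac12(x'-x)^2+\tfrac12\big(V(x)+V(x')\big).
\]
Orbits satisfy $x_{i+1}-2x_i+x_{i-1}=V'(x_i)$, and the momentum is $y_i=(x_{i+1}-x_{i-1})/2$. The lifted map $F_V$ acts on $\A_V=\R^2$.

\paragraph{Billiard maps (B).}
A \emph{table} is a convex domain with analytic boundary of positive curvature. We identify it with its support function $V$, choosing the origin so that $\hat V_{\pm1}=0$. The boundary point with outer normal $e^{\mathrm ix}$ is $\gamma_V(x)=(V+\mathrm iV')(x)e^{\mathrm ix}$, and the radius of curvature is $R_V=V+V''>0$. The generating function is
\[
L_V(x,x')=-|\gamma_V(x')-\gamma_V(x)|,\qquad 0<x'-x<2\pi .
\]
If $\delta\in(0,\pi)$ is the angle between the ray and the boundary, the momentum is $y=-R_V(x)\cos\delta$, and $x_{i+1}-x_i=\delta_i+\delta_{i+1}$. The lifted map $F_V$ acts on $\A_V=\{|y|<R_V(x)\}$. The number $-n\beta_V(2\pi p/n)$ is the maximal perimeter of a $(p,n)$-orbit.

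In both models we call $V$ and $W$ \emph{equivalent} if $W(x)=V(\pm x+t)$ for some $t$. Equivalent functions have the same $\beta$-function, and equivalent tables are the isometric ones.

\paragraph{Negligible sets of analytic functions.}
Let $\Hol_\rho$ be the Fr\'echet space of real functions on $\T$, normalized as above, that extend holomorphically to $|\operatorname{Im}x|<\rho$. For a subset $A$ of $L^2(\T)$ or of $L^2(\T)^2$, let $\mathcal N(A,\epsilon)$ be the least number of $\epsilon$-balls covering $A$, and set
\[
\ent(A)=\limsup_{\epsilon\to0}\frac{\log\mathcal N(A,\epsilon)}{\log^2(1/\epsilon)} .
\]
This is the scale of entropy proper to analytic functions \cite{KT}: the set $\{|\hat V_k|\le e^{-\rho|k|}\}$ has $\ent=1/\rho$.

\begin{definition}
A set is \emph{negligible} if, for every $\eta>0$, it is covered by countably many sets with $\ent\le\eta$.
\end{definition}

\subsection{Global rigidity}

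\begin{theo}\label{thm:B}
There is a negligible set $\mathcal E_{\rm B}$ with the following property. If $V\notin\mathcal E_{\rm B}$ is a table, $W$ is any table, and $\beta_V=\beta_W$ on some interval $(0,\epsilon)$, then the two tables are isometric.
\end{theo}

A \emph{KAM curve} of frequency $\omega$ is an analytic invariant graph on which $F_V$ is analytically conjugate to the rotation by $\omega$, with $\omega/2\pi$ Diophantine. We then call $\omega$ a \emph{KAM frequency} of $V$. For standard maps, fix a Diophantine set $\mathcal D$ of positive measure as in \cite{Hel}, rescaled to the period $2\pi$. The KAM theorem of that paper provides, for each $\rho>0$, a convex open neighbourhood $\mathcal U_\rho$ of $0$ in $\Hol_\rho$ on which every $\omega\in\mathcal D$ is a KAM frequency.

\begin{theo}\label{thm:S}
There is a negligible set $\mathcal E_{\rm S}$ with the following property. If $V\in\mathcal U_\rho\setminus\mathcal E_{\rm S}$ and $W\in\mathcal U_{\rho'}$ for some $\rho,\rho'>0$, and if $\beta_V=\beta_W$, then $W(x)=V(\pm x+t)$ for some $t$.
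\end{theo}

One exceptional set serves all widths of analyticity and all symmetry classes. Recall from \cite{HSY} that a Borel subset of a Fr\'echet space is \emph{shy} if all its translates are null for some compactly supported probability measure. A set is \emph{prevalent} if its complement lies in a shy set.

\begin{coro}\label{cor:gen}
Let $X$ be $\Hol_\rho$, or the subspace of $\Hol_\rho$ fixed by a finite group of maps $x\mapsto\pm x+t$. The conclusion of Theorem~\ref{thm:B} holds for a residual and prevalent set of tables in $X$. The conclusion of Theorem~\ref{thm:S} holds for a residual and prevalent set of potentials in $X\cap\mathcal U_\rho$. In both cases $W$ need not belong to $X$.
\end{coro}

\begin{coro}\label{cor:def}
Let $(V_t)$ be a $C^1$-continuous path of tables with the same unmarked length spectrum. If $V_0\notin\mathcal E_{\rm B}$, then all the $V_t$ are isometric.
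\end{coro}

Both theorems follow from a statement on pairs, which involves no smallness assumption.

\begin{definition}
A pair $(V_1,V_2)$ is \emph{isospectral} if $\beta_{V_1}=\beta_{V_2}$ on an open interval $I$ that contains uncountably many common KAM frequencies of $V_1$ and $V_2$.
\end{definition}

\begin{theo}[Main]\label{thm:main}
In each of the models {\rm(S)} and {\rm(B)}, the set of all non-equivalent isospectral pairs is negligible.
\end{theo}

In particular, the isospectral class of \emph{every} table is negligible.

\subsection{Symmetric potentials}

For deformations of standard maps inside a symmetry class, no exceptional set is needed. Given unit complex numbers $(\xi_k)_{k\ge1}$, put
\[
\mathcal V=\{V:\xi_k\hat V_k\in\R\text{ for all }k\ge1\}.
\]
Even and odd potentials are examples. Every space that is Fourier-separated and stable under truncation in the sense of \cite{Hel} lies in such a $\mathcal V$.

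\begin{theo}\label{thm:even}
Let $V\in\mathcal U_\rho\cap\mathcal V$. Consider the potentials $W\in\mathcal U_\rho\cap\mathcal V$ such that $\beta_W=\beta_V$ on a subset of $\mathcal D$ of positive measure. Among them, $(\hat W_1,\dots,\hat W_n)$ takes at most $2^n$ values, for every $n$. In particular, every continuous $\beta$-preserving deformation in $\mathcal U_\rho\cap\mathcal V$ is constant.
\end{theo}

The corresponding statement in \cite{Hel} uses only a jet of $\beta$, but it requires a generic base potential and an analytic deformation with finite Fourier support.

\subsection{Open problems and perspectives}

We do not prove that the exceptional sets are empty. Since finite-dimensional families are negligible, Theorem~\ref{thm:main} also does not decide whether a given table or potential is determined.

\begin{question}
Is there a non-equivalent isospectral pair in either analytic model?
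\end{question}

Our proof needs orbits whose winding number is comparable to their period. The unmarked length spectrum does not obviously single these out, and we leave the unmarked problem open beyond Corollary~\ref{cor:def}.

\subsection{Organization of the paper}

Section~\ref{sec:setting} collects the facts needed on minimal orbits and KAM curves.

Section~\ref{sec:linear} studies the linearized problem. As in \cite{ADK,DKW}, a periodic orbit near an invariant curve measures Fourier coefficients of the perturbation. Without symmetry it gives only one real combination of them, with a phase that we cannot control. We therefore use many KAM curves at once. Each defines foliations of $\T^2$, and we show that many of these foliations can share a leaf only because of a symmetry. An almost orthogonality argument then shows that, whatever the phases, the linearized operator of a non-equivalent pair is bounded below on all but a small proportion of the modes.

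Section~\ref{sec:rigidity} passes to the nonlinear problem. It uses the concavity of $\beta$ in $V$, which gives one-sided inequalities of the kind exploited in \cite{GL,BBS}. That section also contains the independent proof of Theorem~\ref{thm:even}.

\section{Setting and preliminaries}\label{sec:setting}

\subsection{Minimal orbits}

We use the following results of Aubry--Mather theory; see \cite{Bangert,Siburg}.

\begin{fact}\label{fact:AM}
\begin{enumerate}
\item[(a)] The minimum of $\frac1n\sum_{i=0}^{n-1}L_V(x_i,x_{i+1})$ over $(p,n)$-configurations is $\beta_V(2\pi p/n)$. It is attained exactly on the minimal $(p,n)$-orbits.
\item[(b)] A minimal orbit of rotation number $\omega$ satisfies $|x_{i+j}-x_i-j\omega|\le2\pi$. Limits of minimal orbits are minimal, also when $V$ varies.
\item[(c)] A KAM curve $\Gamma_{V,\omega}$ is the union of all minimal orbits of rotation number $\omega$, and $\beta_V'(\omega)=\frac1{2\pi}\oint_{\Gamma_{V,\omega}}y\,dx$.
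\end{enumerate}
\end{fact}

By (c), the KAM curve of a given frequency is unique. By (b) and (c), if $(\tilde V,\tilde\omega)\to(V,\omega)$, then the minimal orbits of $\tilde V$ with rotation number $\tilde\omega$ converge uniformly to $\Gamma_{V,\omega}$.

Define a weight on $\A_V$ by $w=1$ in (S) and $w=-2\sin\delta$ in (B). For a $(p,n)$-orbit $z=(z_i)$, with $z_i=(x_i,y_i)$, put
\[
\ell_z(Z)=\frac1n\sum_{i=0}^{n-1}w(z_i)Z(x_i).
\]

\begin{lemma}\label{lem:concave}
If $z$ is a minimal $(p,n)$-orbit of $V$, then for every $\tilde V$,
\[
\beta_{\tilde V}(2\pi p/n)-\beta_V(2\pi p/n)\le\ell_z(\tilde V-V).
\]
\end{lemma}

\begin{proof}
Use $(x_i)$ as a test configuration for $\tilde V$. In (S) this is the claim. In (B), let $e_i$ be the unit vector along the $i$-th chord of $z$. The reflection law reads $e_{i-1}-e_i=2\sin\delta_i\,e^{\mathrm ix_i}$. Hence
\[
\sum_i L_{\tilde V}(x_i,x_{i+1})\le-\sum_i\langle\gamma_{\tilde V}(x_{i+1})-\gamma_{\tilde V}(x_i),e_i\rangle=-\sum_i2\sin\delta_i\,\tilde V(x_i),
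\]
with equality when $\tilde V=V$.
\end{proof}

\subsection{KAM curves and nearby periodic orbits}

We parametrize $\Gamma_{V,\omega}$ by the angle $\theta$ in which $F_V$ is the rotation by $\omega$. Let $x_{V,\omega}(\theta)$ and $w_{V,\omega}(\theta)$ be the values of $x$ and $w$ along it, normalized by $x_{V,\omega}(0)=0$.

Uniqueness of the curve and reversibility give two symmetry properties. If $V$ is $2\pi/m$-periodic, so are $x_{V,\omega}-\mathrm{id}$ and $w_{V,\omega}$. If $V$ is even, then $x_{V,\omega}$ is odd and $w_{V,\omega}$ is even.

\begin{fact}\label{fact:KAM}
Let $\omega$ be a KAM frequency of $V^0\in\Hol_\sigma$. Then it is a KAM frequency of every $V$ near $V^0$ in $\Hol_\sigma$, and $x_{V,\omega}\to x_{V^0,\omega}$ in $C^\infty$ as $V\to V^0$. Moreover, near $\Gamma_{V,\omega}=\{\zeta=0\}$ there are coordinates $(\theta,\zeta)$, extending the parameter $\theta$, in which
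\[
F_V(\theta,\zeta)=(\theta+\Omega(\zeta),\zeta)+O(\zeta^{10}),\qquad\Omega(0)=\omega,\quad\Omega'(0)\ne0 .
\]
All sizes and bounds are uniform for $V$ near $V^0$.
\end{fact}

The first part is the invariant curve theorem in the form of \cite{LM}. The second is the Birkhoff normal form. It is obtained by solving finitely many cohomological equations over the rotation by $\omega$, which explains the uniformity.

\begin{lemma}\label{lem:orbits}
In this setting there are $C$, $n_0$ and a neighbourhood of $V^0$ with the following properties. Let $V,\tilde V$ lie in the neighbourhood, let $n\ge n_0$, and assume that $\nu=2\pi p/n-\omega$ satisfies $|\nu|\le2\pi/n$.
\begin{enumerate}
\item[(i)] For every minimal $(p,n)$-orbit $z$ of $V$ there is $\theta_*$ such that, for all $i$,
\[
\Big|x_i-x_{V,\omega}\Big(\theta_*+\frac{2\pi ip}n\Big)\Big|+\Big|w(z_i)-w_{V,\omega}\Big(\theta_*+\frac{2\pi ip}n\Big)\Big|\le C(|\nu|+n^{-2}).
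\]
\item[(ii)] If $z,\tilde z$ are minimal $(p,n)$-orbits of $V,\tilde V$ with $\|V-\tilde V\|_{C^3}+|z_0-\tilde z_0|\le n^{-10}$, then
\[
|\ell_z(Z)-\ell_{\tilde z}(Z)|\le Cn^{-8}\|Z\|_{C^1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By the convergence noted after Fact~\ref{fact:AM}, we may assume that $z$ lies in the domain of the normal form and that $\mu=\max_i|\zeta_i|$ is as small as we wish. Start the orbit at a point where this maximum is attained. During $T=\lfloor c\mu^{-9}\rfloor$ steps, with $c$ small, we have $|\zeta_i-\zeta_0|\le\mu/2$. Therefore $|\theta_T-\theta_0-T\omega|\ge c'T\mu$. On the other hand, Fact~\ref{fact:AM}(b) gives $|\theta_T-\theta_0-T(\omega+\nu)|\le C$. As $T\mu$ is large, $\mu\le C|\nu|=O(1/n)$.

It follows that, for $0\le i\le n$,
\begin{equation}\label{eq:orbit}
\zeta_i=\zeta_0+O(n^{-9}),\qquad\theta_i=\theta_0+i\Omega(\zeta_0)+O(n^{-8}).
\end{equation}
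Since $\theta_n=\theta_0+2\pi p$, we get $\theta_i=\theta_0+2\pi ip/n+O(n^{-8})$. This proves (i).

For (ii), write $\tilde z$ in the coordinates attached to $V$. We have $F_{\tilde V}=F_V+O(n^{-10})$ near the curve, and $\tilde\zeta_0=O(1/n)$. By induction on $i$, \eqref{eq:orbit} also holds for $\tilde z$. Hence $|z_i-\tilde z_i|=O(n^{-8})$ for $0\le i\le n$.
\end{proof}

\subsection{An arithmetic estimate}

Let $\alpha=\omega/2\pi$ be irrational and let $0<\kappa<1$. We call $n$ \emph{$(\omega,\kappa)$-admissible} if $p=\lfloor n\alpha\rfloor$ is coprime to $n$ and $n\alpha-p\le\kappa$.

\begin{lemma}\label{lem:arith}
For every $\epsilon>0$ there is an integer $L$ such that the set of those $l\in\mathbb N$ for which $[lL,(l+1)L)$ contains no admissible integer has upper density at most $\epsilon$.
\end{lemma}

\begin{proof}
Let $P$ be a product of the first few primes, and let $d_P=\prod(1-\ell^{-2})>1/2$, the product running over these primes $\ell$. The rotation by $(1,\alpha)$ on $\Z/P\Z\times\R/P\Z$ is uniquely ergodic. So the condition $\gcd(n,p,P)=1$ has density $d_P$. Moreover, for large $L$, every interval of length $L$ contains at least $\kappa L/2$ integers satisfying both this condition and $n\alpha-p\le\kappa$.

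By Watson's theorem \cite{Watson}, the condition $\gcd(n,\lfloor n\alpha\rfloor)=1$ has density $6/\pi^2$. Hence the integers with $\gcd(n,p,P)=1<\gcd(n,p)$ have density $d_P-6/\pi^2$. This is less than $\epsilon\kappa/2$ if $P$ involves enough primes. An interval with no admissible integer contains at least $\kappa L/2$ of these integers, and the claim follows.
\end{proof}

\section{An almost injective linearized operator}\label{sec:linear}

\subsection{Foliations attached to KAM curves}

Let $\omega$ be a common KAM frequency of $V$ and $W$, and let $c\in\Q\setminus\{0\}$. The closed curves
\[
\big\{\big(x_{V,\omega}(\theta),\,x_{W,\omega}(c\theta+t)\big):\theta\in\R\big\},\qquad t\in\R,
\]
are the leaves of an analytic foliation $\mathcal F_\omega(V,W,c)$ of $\T^2$.

\begin{proposition}\label{prop:leaf}
Let $V,W$ be nonconstant, with $\beta_V=\beta_W$ on an open interval $I$. Assume that one curve is a leaf of $\mathcal F_\omega(V,W,c)$ for uncountably many common KAM frequencies $\omega\in I$. Then $c=\pm1$, and the curve is the graph of a map $x\mapsto cx+t$ such that $W(cx+t)=V(x)$.
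\end{proposition}

\begin{proof}
Replacing $W$ by its reflection if needed, we may take $c=j/j'$ with $j,j'$ positive and coprime. The curve lifts to the graph of an increasing analytic diffeomorphism $h$ of $\R$ such that $h(x+2\pi j')=h(x)+2\pi j$ and
\[
h(x_{V,\omega}(\theta))=x_{W,\omega}(c\theta+t_\omega)
\]
for $\omega$ in an uncountable set $S$. After removing countably many points, every point of $S$ is a condensation point of $S$. We write $\mathrm{pr}$ for the projection $(x,y)\mapsto x$.

\smallskip\noindent\emph{(i) An affine conjugacy.}
Fix $\omega_*\in S$. Along $\Gamma_{W,\omega_*}$, use the frame formed by the tangent vector and the vertical vector. By the twist condition, $DF_W$ is upper triangular in this frame, with three positive entries. Hence $\partial_y(\mathrm{pr}\,F_W^{j})>0$ on that curve. By the implicit function theorem, the equation
\begin{equation}\label{eq:conj}
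\mathrm{pr}\circ F_W^{j}\circ H=h\circ\mathrm{pr}\circ F_V^{j'}
\end{equation}
defines an analytic map $H(x,y)=(h(x),H_2(x,y))$ from a neighbourhood of $\Gamma_{V,\omega_*}$ to a neighbourhood of $\Gamma_{W,\omega_*}$.

From now on take $\omega\in S$ close to $\omega_*$. By local uniqueness, $H$ sends the point of parameter $\theta$ on $\Gamma_{V,\omega}$ to the point of parameter $c\theta+t_\omega$ on $\Gamma_{W,\omega}$. Therefore $HF_V^{j'}=F_W^{j}H$ on these curves. They accumulate on $\Gamma_{V,\omega_*}$, so the identity holds in a neighbourhood of it.

The Jacobian of $H$ is thus $F_V^{j'}$-invariant. It is also $2\pi j'$-periodic in $x$, hence constant on each $\Gamma_{V,\omega}$. By Stokes' formula and Fact~\ref{fact:AM}(c), its mean over the region between $\Gamma_{V,\omega}$ and $\Gamma_{V,\omega'}$ is
\[
\frac{2\pi j\,(\beta_W'(\omega)-\beta_W'(\omega'))}{2\pi j'\,(\beta_V'(\omega)-\beta_V'(\omega'))}=c .
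\]
Letting $\omega'\to\omega$ in $S$, we see that the Jacobian equals $c$ on all these curves, hence identically. Consequently
\[
H(x,y)=\Big(h(x),\frac{cy+A(x)}{h'(x)}\Big)
\]
for an analytic function $A$. This formula defines $H$ on all of $\R^2$.

\smallskip\noindent\emph{(ii) Standard maps.}
The identity $HF_V^{j'}=F_W^jH$ extends to $\R^2$. For fixed $x$, we have $\mathrm{pr}\,F_V^{j'}(x,y)=j'y+O(1)$ as $y\to\infty$, and similarly for $W$. Also $h(x)-cx$ is bounded. So \eqref{eq:conj} gives $jc/h'(x)=cj'$, that is, $h'=c$. Thus $H(x,y)=(cx+t,y+B(x))$ with $B=A/c$.

The involution $\iota(x,y)=(x,-y)$ conjugates each standard map to its inverse, so $\iota H\iota$ also intertwines $F_V^{j'}$ and $F_W^j$. Hence $(\iota H\iota)^{-1}H(x,y)=(x,y+2B(x))$ commutes with $F_V^{j'}$. It follows that $\mathrm{pr}\,F_V^{j'}(x,y+2kB(x))$ does not depend on $k\in\Z$, which forces $B=0$.

If $c=1$, then $W'(x+t)=V'(x)$ and we are done. Suppose $c\ne1$. Since $H$ preserves the momentum, $u=x_{V,\omega}$ satisfies
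\[
u(\theta+\omega)-u(\theta-\omega)=c\big(u(\theta+\omega/c)-u(\theta-\omega/c)\big).
\]
If $u-\mathrm{id}$ has a nonzero Fourier coefficient of index $k\neq0$, then $\sin k\omega=c\sin(k\omega/c)$. This happens for only countably many $\omega$. For any other $\omega$ we get $u=\mathrm{id}$, hence $V'=0$, a contradiction.

\smallskip\noindent\emph{(iii) Billiards.}
The open set $\A_V\cap H^{-1}\A_W$ meets each vertical in an interval containing a point of $\Gamma_{V,\omega_*}$. It is therefore connected. So \eqref{eq:conj} holds on it and, by continuity, at the endpoints of these intervals.

The billiard map extends continuously to the closed strip. It advances $x$ by $0$ where $\delta=0$, by $2\pi$ where $\delta=\pi$, and by an amount strictly in between elsewhere. Let $z$ be an endpoint. By \eqref{eq:conj}, $z$ has $\delta=0$ if and only if $H(z)$ does, and likewise for $\delta=\pi$. Since $z$ or $H(z)$ lies on the boundary of its strip, both do. Thus $H$ maps each fibre of $\A_V$ affinely onto a fibre of $\A_W$. It follows that $H$ preserves $\delta$ and that $h'\cdot R_W\circ h=cR_V$.

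As $\delta\to0$, each bounce advances $x$ by $2\delta+o(\delta)$. So \eqref{eq:conj} gives $j=h'j'$. Hence $h(x)=cx+t$ and $R_W\circ h=R_V$.

If $c=1$ we are done, by the normalization of the first harmonics. Suppose $c\ne1$. Let $u=x_{V,\omega}$, and let $\delta(\theta)$ be the angle along $\Gamma_{V,\omega}$. The relation $x_1-x_0=\delta_0+\delta_1$ for the two tables gives
\[
u(\theta+\omega)-u(\theta)=\delta(\theta)+\delta(\theta+\omega),\qquad
c\big(u(\theta+\omega/c)-u(\theta)\big)=\delta(\theta)+\delta(\theta+\omega/c).
\]
If $\hat\delta_k\ne0$ for some $k\ne0$, then $c\cot(k\omega/2)=\cot(k\omega/2c)$. The two sides have different expansions at $\omega=0$, so this happens for only countably many $\omega$. Therefore $\delta_1=\delta_0$ on uncountably many curves, hence on $\A_V$. Every chord then meets the boundary at equal angles, so $V$ is a disc, a contradiction.
\end{proof}

\subsection{Almost orthogonality}\label{sub:orth}

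For the rest of the section, fix a non-equivalent isospectral pair $(V_1^0,V_2^0)\in\Hol_\sigma^2$, with interval $I$. For $a\in\{1,2\}$, let $G_a$ be the group of maps $x\mapsto\pm x+t$ that preserve $V_a^0$.

Assume first that both functions are nonconstant. After translating each of them, $G_a$ is generated by $x\mapsto x+2\pi/m_a$ and possibly by $x\mapsto-x$. In the latter case we call $a$ a \emph{mirror index}. We only consider pairs $(V_1,V_2)$ close to $(V_1^0,V_2^0)$ in which $V_a$ is $G_a$-invariant, and we abbreviate $x_{a,\omega}=x_{V_a,\omega}$ and $w_{a,\omega}=w_{V_a,\omega}$.

Let $\mathcal H_N$ be the Euclidean space of pairs $Z=(Z_1,Z_2)$, where $Z_a$ is a real $G_a$-invariant trigonometric polynomial of degree at most $N$. Its dimension is at most $6N$.

At most one of the two functions can be constant, since $\beta$ determines the radius of a disc. If $V_a^0$ is constant, then $G_a$ is the whole group and $Z_a$ is a constant. At the cost of one dimension, $Z_a$ vanishes on the subspaces $E$ considered below. In that case we set $m_a=1$ and omit the index $a$ from all the arguments of this section.

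An uncountable set cannot be a countable union of countable sets. So there are a constant $C_0\ge1$ and an uncountable set $S\subset I$ of common KAM frequencies such that, for each $\omega\in S$, Lemma~\ref{lem:orbits} holds with $C=C_0$ near both $V_a^0$, and
\[
C_0^{-1}<x_{a,\omega}'<C_0,\qquad C_0^{-1}<|w_{a,\omega}|<C_0 .
\]
The neighbourhoods on which this holds depend on $\omega$, but only finitely many frequencies will be used. Put $A=C_0^3$.

Given a subspace $E\subset\mathcal H_N$ with orthonormal basis $Z^1,\dots,Z^d$, define
\[
v_{a,\omega}(k)=\Big(\int_\T w_{a,\omega}(\theta)\,Z^i_a(x_{a,\omega}(\theta))\,e^{-\mathrm ik\theta}\Big)_{1\le i\le d}\in\C^d,\qquad k\in\Z .
\]
Parseval's identity gives
\begin{equation}\label{eq:v}
|v_{a,\omega}(k)|^2\le A,\qquad\sum_{a}\sum_{k}|v_{a,\omega}(k)|^2\ge\frac dA .
\end{equation}
Non-stationary phase gives $|v_{a,\omega}(k)|=O(N^{1/2}|k|^{-3})$ for $|k|\ge2C_0N$. Hence
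\begin{equation}\label{eq:tail}
\sum_{|k|\ge2C_0N}|v_{a,\omega}(k)|=o(1)\qquad(N\to\infty).
\end{equation}
Moreover, $v_{a,\omega}(-k)=\overline{v_{a,\omega}(k)}$. The vector $v_{a,\omega}(k)$ vanishes unless $m_a$ divides $k$, and it is real if $a$ is a mirror index.

A \emph{type} is a triple $(a,a',c)$ with $a,a'\in\{1,2\}$ and $c\in\Q\setminus\{0\}$. Its foliations are the $\mathcal F_\omega(V_a^0,V_{a'}^0,c)$. The types $(a,a,1)$ are called \emph{diagonal}. The type $(a,a,-1)$, for a mirror index $a$, is called a \emph{mirror} type. All other types are \emph{ordinary}. For a diagonal type, the graphs of the rotations in $G_a$ are called \emph{trivial leaves}.

\begin{lemma}\label{lem:select}
Fix a finite list of diagonal or ordinary types, an uncountable subset $S'\subset S$ and an integer $J$. There is a set $S_J\subset S'$ of $J$ frequencies such that, for each type in the list, the $J$ foliations are distinct, and no nontrivial leaf belongs to three of them.
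\end{lemma}

\begin{proof}
By Proposition~\ref{prop:leaf}, a nontrivial leaf occurs for only countably many $\omega\in S$. By analyticity, two distinct foliations share only finitely many leaves. Choose the frequencies one at a time. For each type, require the new foliation to avoid the nontrivial leaves shared by two earlier ones, and also one chosen nontrivial leaf of each earlier one. This excludes only countably many frequencies.
\end{proof}

In the next lemma, the essential point is that the bound does not depend on $J$. The proof uses defect measures, in the spirit of \cite{Gerard}.

\begin{lemma}\label{lem:orth}
Let $S_J$ be as in Lemma~\ref{lem:select}. Consider a sequence of data $(N,V_1,V_2,E)$ with $N\to\infty$ and $(V_1,V_2)\to(V_1^0,V_2^0)$. For a type $(a,a',j/j')$ in the list, with $j/j'$ in lowest terms and $j'>0$, put
\[
f_\omega(s)=\sum_{n\in\Z}\big\langle v_{a,\omega}(jn),v_{a',\omega}(j'n)\big\rangle e^{\mathrm ins}.
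\]
Let $\chi=1$ for an ordinary type and $\chi(s)=e^{\mathrm im_as}-1$ for a diagonal type. Then
\[
\limsup\frac1N\sum_{\omega\in S_J}\|\chi f_\omega\|^2\le C_1,
\]
where $C_1$ depends only on $C_0$.
\end{lemma}

\begin{proof}
Let $K(x,x')=\sum_iZ^i_a(x)Z^i_{a'}(x')$. It is a block of the kernel of the orthogonal projection onto $E$, so $\|K\|^2\le d\le6N$. With $\theta=x_{a,\omega}^{-1}(x)$ and $\theta'=x_{a',\omega}^{-1}(x')$, define on $\T^2$
\[
s_\omega=j\theta-j'\theta',\qquad g_\omega=\frac{w_{a,\omega}(\theta)\,w_{a',\omega}(\theta')}{x_{a,\omega}'(\theta)\,x_{a',\omega}'(\theta')} .
\]
For every $u\in L^2(\T)$ we have
\begin{equation}\label{eq:dual}
\int_\T f_\omega\bar u=\int_{\T^2}K\,g_\omega\,\bar u\circ s_\omega,\qquad\|g_\omega\,u\circ s_\omega\|\le A\|u\| .
\end{equation}
Along the sequence, $s_\omega$ and $g_\omega$ converge in $C^\infty$. The fibres of the limit $s^0_\omega$ are the leaves of the given type.

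Put $u_\omega=N^{-1/2}|\chi|^2f_\omega$ and $X=N^{-1}\sum_\omega\|\chi f_\omega\|^2$. By \eqref{eq:dual},
\begin{equation}\label{eq:X}
X\le\sqrt6\,\Big\|\sum_\omega g_\omega\,u_\omega\circ s_\omega\Big\|,\qquad\sum_\omega\|u_\omega\|^2\le4X .
\end{equation}
The functions $N^{-1/2}f_\omega$ are bounded in $L^2$, and their Fourier coefficients are $O(N^{-1/2})$ by \eqref{eq:v}. So $u_\omega$ tends weakly to $0$. Passing to a subsequence, we may assume that $X$ converges to its upper limit and that $|u_\omega|^2$ converges weakly to a measure $\nu_\omega$ on $\T$. Because of the factor $\chi$, this measure has no atom at the values corresponding to trivial leaves.

Fix $\omega\ne\omega'$. The set $D=\{ds^0_\omega\wedge ds^0_{\omega'}=0\}$ is a proper analytic subset of $\T^2$. Let $0\le\varphi\le1$ be a smooth function equal to $1$ near $D$. We split the scalar product of $g_\omega u_\omega\circ s_\omega$ and $g_{\omega'}u_{\omega'}\circ s_{\omega'}$ using $1-\varphi$ and $\varphi$.

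On the support of $1-\varphi$, the maps $(s_\omega,s_{\omega'})$ are local diffeomorphisms. They push $(1-\varphi)g_\omega g_{\omega'}$ forward to densities that converge uniformly. Since $u_\omega\otimes\bar u_{\omega'}$ tends weakly to $0$, this part tends to $0$.

By the Cauchy--Schwarz inequality, the upper limit of the other part is at most
\[
A^2\Big(\int\varphi_\omega\,d\nu_\omega\Big)^{1/2}\Big(\int\varphi_{\omega'}\,d\nu_{\omega'}\Big)^{1/2},
\]
where $\varphi_\omega(s)$ is the average of $\varphi$ over the fibre $\{s^0_\omega=s\}$, parametrized by $\theta$. Let $\varphi$ decrease to the indicator function of $D$. A fibre either meets $D$ in a finite set or lies in $D$, and in the second case it is a common leaf. So $\varphi_\omega$ decreases to the indicator function of the set $\Lambda_{\omega\omega'}$ of values of $s^0_\omega$ on the leaves shared with $\omega'$. The scalar product therefore has upper limit, in modulus, at most
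\[
\tfrac12A^2\big(\nu_\omega(\Lambda_{\omega\omega'})+\nu_{\omega'}(\Lambda_{\omega'\omega})\big).
\]

By Lemma~\ref{lem:select}, for fixed $\omega$ the sets $\Lambda_{\omega\omega'}$ are disjoint up to $\nu_\omega$-null sets. Adding the terms $\omega=\omega'$, we obtain
\[
\limsup\Big\|\sum_\omega g_\omega\,u_\omega\circ s_\omega\Big\|^2\le2A^2\sum_\omega\nu_\omega(\T)\le8A^2\lim X .
\]
Together with \eqref{eq:X}, this gives $\lim X\le48A^2$.
\end{proof}

\subsection{Counting the small eigenvalues}

\begin{theorem}\label{thm:rank}
Let $\eta>0$. There are constants $c_*,C_*>0$, a finite set $S_J\subset S$, a neighbourhood $\mathcal O$ of $(V_1^0,V_2^0)$ and, for all large $N$, a family $\mathcal R_N$ of pairs $r=(p,n)$, with the following properties.
\begin{enumerate}
\item[(i)] We have $\#\mathcal R_N\le C_*N$. Each $(p,n)\in\mathcal R_N$ satisfies $c_*N\le n\le C_*N$, and $|n\omega-2\pi p|\le2\pi$ for some $\omega\in S_J$.
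\item[(ii)] For every $G_1\times G_2$-invariant pair $(V_1,V_2)\in\mathcal O$ and every choice of minimal $r$-orbits $z_{a,r}$ of $V_a$, the quadratic form
\[
Q(Z)=\sum_{r\in\mathcal R_N}\Lambda_r(Z)^2,\qquad\Lambda_r(Z)=\ell_{z_{1,r}}(Z_1)-\ell_{z_{2,r}}(Z_2),
\]
has fewer than $\eta N$ eigenvalues below $c_*$ on $\mathcal H_N$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{(i) Choice of the constants.}
We may assume $\eta<1$. Put
\[
\lambda=\frac{\eta}{20AC_0},\qquad\epsilon=\frac{\lambda}{4A},\qquad m=m_1m_2,
\]
and choose an integer $M$ with $M\lambda/2\ge2A+1$. The integers
\[
j_i=m(2^M+2^i),\qquad0\le i<M,
\]
have distinct $2$-adic valuations, so no two of the functions $\cos(j_i\phi)$ have a common zero. By compactness there is $c_M\in(0,2]$ such that
\begin{equation}\label{eq:cos}
\text{for each }\phi,\quad4\cos^2(j_i\phi)\ge c_M\ \text{ for all $i$ except at most one.}
\end{equation}
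Put $j_{\max}=\lceil2^{M+1}m/\epsilon\rceil$. Our list of types consists of the diagonal types and of the ordinary types with slope $j/j'$, where $0<|j|,|j'|\le j_{\max}$.

Next we take a small $\kappa>0$, specified in step (ii), which depends only on the constants above. By Lemma~\ref{lem:arith}, applied with $\epsilon/4$, one integer $L$ serves for all $\omega$ in an uncountable set $S'\subset S$. Finally we take $J$ large compared with all these constants, and let $S_J\subset S'$ be given by Lemma~\ref{lem:select}.

Let $B=\lceil2C_0N/(2^MmL)\rceil$, and consider the blocks $[lL,(l+1)L)$ for $0\le l<B$. Call a block \emph{good} for $\omega$ if $l\ge\epsilon B/2$ and it contains an $(\omega,\kappa)$-admissible integer. For large $N$, at most $\epsilon B$ blocks are not good. For each $\omega\in S_J$, pick one admissible $n$ in each good block, and put $p=\lfloor n\omega/2\pi\rfloor$. These pairs form $\mathcal R_N$. They satisfy assertion (i) of the theorem, and
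\begin{equation}\label{eq:ranges}
\#\mathcal R_N\le JB,\qquad j_{\max}\,n\ge2C_0N,\qquad2C_0N\le j_iBL\le4C_0N .
\end{equation}

Consider any sequence of data as in Lemma~\ref{lem:orth} with $\dim E\ge\eta N$, and any choice of minimal orbits. We shall prove that
\begin{equation}\label{eq:goal}
\tr(Q|_E)\ge c_MJB/5
\end{equation}
for large $N$. The right-hand side is at least $c'N$, with $c'>0$ independent of the sequence. This proves the theorem with any sufficiently small $c_*<c'/6$. Indeed, if assertion (ii) failed for every $\mathcal O$ and for arbitrarily large $N$, the spans of the eigenvectors with eigenvalue below $c_*$ would give a sequence with $\tr(Q|_E)\le6Nc_*$.

Shrinking $E$ by at most $2J+1$ dimensions, we may assume that $v_{a,\omega}(0)=0$ for all $a$ and all $\omega\in S_J$, and that $d\ge\eta N/2$.

\smallskip\noindent\emph{(ii) Reduction to Riemann sums.}
Let $r=(p,n)$ be attached to $\omega$. Since $p$ and $n$ are coprime, Lemma~\ref{lem:orbits}(i) compares $\ell_{z_{a,r}}$ with
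\[
\tilde\ell_{a,r}(Z_a)=\frac1n\sum_{i=0}^{n-1}\big(w_{a,\omega}\cdot Z_a\circ x_{a,\omega}\big)\Big(\theta_{a,r}+\frac{2\pi i}n\Big)
\]
for some $\theta_{a,r}$. Corresponding points and weights differ by at most $7C_0\kappa/n$. The points of the Riemann sum are $2\pi/(C_0n)$-separated. So, for small $\kappa$, the intervals joining corresponding points are disjoint, with total length at most $7C_0\kappa$. Integrating $|Z_a'|$ over them and using $\|Z_a'\|\le N\|Z_a\|$, we get
\[
|\ell_{z_{a,r}}(Z_a)-\tilde\ell_{a,r}(Z_a)|\le\Big(C_0\sqrt{14\pi C_0\kappa}\;\frac Nn+o(1)\Big)\|Z_a\| .
\]
Here $N/n\le j_{\max}$. We fix $\kappa$ so small that, for large $N$, the functional $\tilde\Lambda_r=\tilde\ell_{1,r}-\tilde\ell_{2,r}$ satisfies $\|\Lambda_r-\tilde\Lambda_r\|^2\le c_M/16$ on $\mathcal H_N$.

Let $Y_r=(\tilde\Lambda_r(Z^i))_{i\le d}\in\R^d$. By the triangle inequality, and since $(2^{-1/2}-1/4)^2>1/5$, estimate \eqref{eq:goal} follows from
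\begin{equation}\label{eq:goal2}
\sum_r|Y_r|^2\ge c_MJB/2 .
\end{equation}
Put $\phi_{a,r}=n\theta_{a,r}$. Expanding the Riemann sums in Fourier series and using \eqref{eq:tail} and \eqref{eq:ranges}, we find
\[
Y_r=\sum_{a}(-1)^{a-1}\sum_{0<|j|\le j_{\max}}e^{\mathrm ij\phi_{a,r}}\,v_{a,\omega}(jn)+o(1).
\]
Thus, up to $o(1)$, $|Y_r|^2$ is a sum of the terms $\langle v_{a,\omega}(jn),v_{a',\omega}(j'n)\rangle$ with coefficients of modulus one. We sort these terms by their type $(a,a',j/j')$.

\smallskip\noindent\emph{(iii) Ordinary terms.}
Fix $a,a',j,j'$ of ordinary type. For each $\omega$, the terms with different $n$ are different Fourier coefficients of $f_\omega$. By Lemma~\ref{lem:orth} and the Cauchy--Schwarz inequality,
\[
\sum_r\big|\langle v_{a,\omega}(jn),v_{a',\omega}(j'n)\rangle\big|\le(JB)^{1/2}(2C_1N)^{1/2}=JB\cdot O(J^{-1/2}).
\]
Here and below, the constant in $O(J^{-1/2})$ does not depend on $J$, and $N$ is large. There are at most $(4j_{\max})^2$ such sums.

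\smallskip\noindent\emph{(iv) Diagonal and mirror terms.}
For a given index $a$, these terms add up to
\[
\sum_{j=1}^{j_{\max}}4\cos^2(j\phi_{a,r})\,|v_{a,\omega}(jn)|^2
\]
if $a$ is a mirror index, and to $\sum_{j=1}^{j_{\max}}2|v_{a,\omega}(jn)|^2$ otherwise. All the summands are nonnegative, so we may keep only $j=j_0,\dots,j_{M-1}$. By \eqref{eq:cos} and \eqref{eq:v}, the total contribution of these terms to $|Y_r|^2$ is at least
\begin{equation}\label{eq:main-terms}
c_M\Big(\sum_{i=0}^{M-1}\sum_a|v_{a,\omega}(j_in)|^2-2A\Big).
\end{equation}

Fix $i$. By \eqref{eq:v}, \eqref{eq:tail} and \eqref{eq:ranges}, the average of $\sum_a|v_{a,\omega}(k)|^2$ over $0\le k<j_iBL$ is at least $\lambda$. Put
\[
D_{a,\omega}(k)=|v_{a,\omega}(k+m_a)|^2-|v_{a,\omega}(k)|^2 .
\]
Let $n$ lie in the $l$-th block, and let $\mathcal K=[j_ilL,j_i(l+1)L)$. The integer $j_in\in\mathcal K$ is a multiple of $m_a$, and $v_{a,\omega}$ is supported on such multiples. So the average of $|v_{a,\omega}|^2$ over $\mathcal K$ is at most
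\[
|v_{a,\omega}(j_in)|^2+\sum_{k\in\mathcal K}|D_{a,\omega}(k)| .
\]
The blocks that are not good account for at most $2A\epsilon=\lambda/2$ in the overall average. Summing over the good blocks and over $\omega$ gives
\[
\sum_r\sum_a|v_{a,\omega}(j_in)|^2\ge\frac{\lambda}2JB-\sum_{\omega}\sum_a\sum_{0\le k<4C_0N}|D_{a,\omega}(k)| .
\]
For the diagonal type $(a,a,1)$ we have $\sum_k|D_{a,\omega}(k)|^2=\|\chi f_\omega\|^2$. By Lemma~\ref{lem:orth} and the Cauchy--Schwarz inequality, the last sum above is $O(NJ^{1/2})=JB\cdot O(J^{-1/2})$.

Summing \eqref{eq:main-terms} over $r$ and using step (iii), we conclude that
\[
\sum_r|Y_r|^2\ge JB\Big(c_M\big(M\lambda/2-2A\big)-O(J^{-1/2})\Big)\ge JB\big(c_M-O(J^{-1/2})\big).
\]
For large $J$ this is \eqref{eq:goal2}.
\end{proof}

\section{Rigidity of the \texorpdfstring{$\beta$}{beta}-function}\label{sec:rigidity}

\subsection{From the linear estimate to entropy}

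\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a rational $\sigma>0$, an integer $K$, an open interval $I$ with rational endpoints, and groups $G_1,G_2$ in the standard position of Section~\ref{sub:orth}. Let $\mathcal P$ be the set of pairs $(V_1,V_2)$ such that
\[
V_a\text{ is }G_a\text{-invariant},\qquad|\hat V_{a,k}|\le Ke^{-2\sigma|k|},\qquad\beta_{V_1}=\beta_{V_2}\text{ on }I .
\]
Let $\mathcal P_0\subset\mathcal P$ consist of the non-equivalent pairs whose symmetry groups are exactly $G_1,G_2$ and which have uncountably many common KAM frequencies in $I$.

After translating each of its two components, every non-equivalent isospectral pair belongs to one of the countably many sets $\mathcal P_0$. Allowing these translations multiplies covering numbers by $O(\epsilon^{-2})$ and radii by a constant, which does not affect $\ent$. By the Lindel\"of property, it therefore suffices to prove the following: for every $\eta>0$, each point of $\mathcal P_0$ has a neighbourhood $\mathcal O$ in $\Hol_\sigma^2$ with $\ent(\mathcal P\cap\mathcal O)\le\eta/\sigma$.

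Take $\mathcal O$ and $\mathcal R_N$ from Theorem~\ref{thm:rank}, with $\mathcal O$ so small that Lemma~\ref{lem:orbits} applies to each $\omega\in S_J$. Let $N$ be large, so that $2\pi p/n\in I$ for all $(p,n)\in\mathcal R_N$. For each pair in $\mathcal P\cap\mathcal O$, choose minimal orbits $z_{a,r}$, for $r\in\mathcal R_N$, starting with $x_0\in[0,2\pi)$.

\smallskip\noindent\emph{(i) Freezing the orbits.}
Partition $\mathcal P\cap\mathcal O$ into pieces on which each $V_a$ varies by at most $N^{-11}$ in $C^3$, and the initial point of each $z_{a,r}$ varies by at most $N^{-11}$. The first requirement can be met with $\exp O(\log^2N)$ pieces. The second concerns $O(N)$ points in a bounded planar region. So the total number of pieces is $\exp O(N\log N)$.

Fix a piece and one pair in it. Denote by $\ell^*_{a,r}$, $\Lambda_r^*$ and $Q^*$ the functionals and the quadratic form of that pair. By Lemma~\ref{lem:orbits}(ii), for any pair in the piece,
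\begin{equation}\label{eq:freeze}
|\ell_{z_{a,r}}(Z_a)-\ell^*_{a,r}(Z_a)|\le CN^{-8}\|Z_a\|_{C^1}.
\end{equation}

\smallskip\noindent\emph{(ii) A cone condition.}
Let $(V_1,V_2)$ and $(\tilde V_1,\tilde V_2)$ lie in the piece, and put $Z_a=\tilde V_a-V_a$. Lemma~\ref{lem:concave}, applied in both directions, gives
\[
\ell_{\tilde z_{a,r}}(Z_a)\le\beta_{\tilde V_a}(2\pi p/n)-\beta_{V_a}(2\pi p/n)\le\ell_{z_{a,r}}(Z_a).
\]
The middle term does not depend on $a$, because both pairs belong to $\mathcal P$. By \eqref{eq:freeze},
\[
|\Lambda_r^*(Z)|\le CN^{-8}\|Z\|_{C^1}.
\]
Let $Y\in\mathcal H_N$ be the Fourier truncation of $Z$. Then $\|Z-Y\|_{C^1}\le Ce^{-\sigma N}$ and $\|Y\|_{C^1}\le CN^{3/2}\|Y\|$. Summing over $r$, we get
\[
Q^*(Y)^{1/2}\le CN^{-6}\|Y\|+CNe^{-\sigma N}.
\]
Let $\Pi$ be the orthogonal projection onto the span of the eigenvectors of $Q^*$ with eigenvalue below $c_*$. Its rank is less than $\eta N$, and $c_*\|Y-\Pi Y\|^2\le Q^*(Y)$. Therefore, for large $N$,
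\begin{equation}\label{eq:cone}
\|Z\|\le2\|\Pi Z\|+CNe^{-\sigma N}.
\end{equation}

\smallskip\noindent\emph{(iii) Counting.}
The image of the piece under $\Pi$ is a bounded set in dimension less than $\eta N$. It is covered by $(Ce^{\sigma N})^{\eta N}$ sets of diameter $e^{-\sigma N}$. By \eqref{eq:cone}, their preimages in the piece have diameter at most $CNe^{-\sigma N}$. Adding over the pieces,
\[
\log\mathcal N\big(\mathcal P\cap\mathcal O,\,CNe^{-\sigma N}\big)\le\eta\sigma N^2+O(N\log N).
\]
This gives $\ent(\mathcal P\cap\mathcal O)\le\eta/\sigma$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:B} and~\ref{thm:S}]
In each model, let the exceptional set be the projection to the first factor of the set in Theorem~\ref{thm:main}. It is negligible. It remains to check that the pairs in the two statements are isospectral.

For standard maps, every element of $\mathcal D$ is a common KAM frequency. For billiards we use Lazutkin's theorem \cite{Laz}, in the analytic form given in \cite{FKT}. It provides a set of Diophantine numbers, independent of the table and having $0$ as a density point, whose sufficiently small elements are KAM frequencies of any given table. So any two tables have uncountably many common KAM frequencies in $(0,\epsilon)$.
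\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:def}]
We use the standard argument of \cite{Siburg,DKW}. By Sard's theorem, the length spectrum has measure zero. The maximal perimeter of $(p,n)$-orbits is continuous in $t$ and takes its values in this fixed set, so it is constant. Thus $\beta_{V_t}=\beta_{V_0}$, and Theorem~\ref{thm:B} applies.
\end{proof}

\subsection{Deformations of symmetric potentials}

We recall from \cite{Hel}, after rescaling, what is needed. For $V\in\mathcal U_\rho$ there is a zero-mean function $u(\theta,q)$, analytic in $\theta$ and holomorphic in $q$ on a domain containing $0$, such that
\begin{equation}\label{eq:EL}
(q^k-2+q^{-k})\,\hat u_k=\big(V'(\mathrm{id}+u)\big)^{\wedge}_k .
\end{equation}
There is also a function $\Phi(V)(q)$, holomorphic in $V$ and on the same domain in $q$. It satisfies
\[
\beta_V(\omega)=\frac{\omega^2}2+\Phi(V)(e^{\mathrm i\omega})\quad(\omega\in\mathcal D),\qquad D\Phi(V)[Z]=\int_\T Z(\theta+u(\theta,q)).
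\]
By the quasianalyticity proved in \cite{CMSS}, $\Phi(V)$ is determined by the values of $\beta_V$ on any subset of $\mathcal D$ of positive measure. We now expand at $q=0$, as is done for the curves in \cite{CMS}.

\begin{proof}[Proof of Theorem~\ref{thm:even}]
Write $\Phi(V)(q)=\sum_nc_n(V)q^n$. For $k\ne0$, equation \eqref{eq:EL} reads
\[
\hat u_k=q^{|k|}(1-q^{|k|})^{-2}\big(V'(\mathrm{id}+u)\big)^{\wedge}_k .
\]
Hence $u=\sum_{j\ge1}q^ju_j$, where $u_j$ is a trigonometric polynomial of degree at most $j$, and the coefficient of $e^{\pm\mathrm ij\theta}$ in $u_j$ is $\pm\mathrm ij\hat V_{\pm j}$.

The coefficient of $q^n$ in $Z(\theta+u)$ is therefore a finite sum of derivatives of $Z$ multiplied by trigonometric polynomials of degree at most $n$. So $Dc_n(V)[Z]=0$ whenever $\hat Z_k=0$ for $|k|\le n$.

For $Z=e^{-\mathrm inx}$, only the top coefficients of the $u_j$ contribute. Thus $Dc_n(V)[e^{-\mathrm inx}]$ is the coefficient of $z^n$ in $\exp\big(n\sum_{j\ge1}j\hat V_jz^j\big)$, that is,
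\[
Dc_n(V)[e^{-\mathrm inx}]=n^2\hat V_n+P_n(\hat V_1,\dots,\hat V_{n-1})
\]
for a polynomial $P_n$. In the same way, $Dc_n(V)[e^{\mathrm inx}]$ is the complex conjugate of this number.

Consider the convex set of those $W\in\mathcal U_\rho\cap\mathcal V$ with prescribed $\hat W_1,\dots,\hat W_{n-1}$, and put $t=\xi_n\hat W_n\in\R$. On this set the formulas above give
\[
c_n(W)=n^2t^2+2\operatorname{Re}(\xi_nP_n)\,t+\text{const}.
\]
So the equation $c_n(W)=c_n(V)$ allows at most two values of $\hat W_n$. Induction on $n$ gives the bound $2^n$. Along a continuous deformation, each Fourier coefficient takes finitely many values and is therefore constant.
\end{proof}

\subsection{Shyness of negligible sets}

\begin{proof}[Proof of Corollary~\ref{cor:gen}]
After a translation, $X$ contains $\cos kx$ for all $k\ge2$ divisible by some integer $m$. Let $\mu$ be the law of
\[
\sum_{k\ge2,\ m\mid k}t_k\,e^{-2\rho k}\cos kx,
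\]
where the $t_k$ are independent and uniform on $[-1,1]$. This measure has compact support in $X$. An $L^2$-ball of radius $e^{-T}$ confines each $t_k$ to an interval of length $Ce^{2\rho k-T}$. Using the indices with $2\rho k<T$, we see that the ball has measure at most
\[
\exp\Big(-\frac{T^2}{4\rho m}+O(T)\Big).
\]
Hence a set with $\ent<1/(4\rho m)$ has an $L^2$-closure all of whose translates are $\mu$-null. This closure meets $X$ in a closed shy set, which has empty interior \cite{HSY}. So a negligible set meets $X$ inside a countable union of closed nowhere dense sets, and all translates of this union are $\mu$-null. Applying this to $\mathcal E_{\rm B}$ and $\mathcal E_{\rm S}$ proves the corollary.
\end{proof}

The same estimate shows that negligible sets are null for the law of a Fourier series with independent Gaussian coefficients of standard deviation $e^{-\rho|k|}$, for any $\rho>0$.

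\end{document}
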